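\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathcal{O}}
\newcommand\E{\mathcal{E}}

\begin{document}
\title{Hyperelliptic curves with maximal correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The square of a curve $C$ has maximal Picard number exactly when $JC$ is isogenous to a power of an elliptic curve with complex multiplication. Whether the genus of such curves is bounded is a case of a question of Ekedahl and Serre. For hyperelliptic curves we prove that the genus is at most $13$ as soon as the CM field has odd discriminant. If the discriminant is even, either the genus is at most $5$ or the curve is of a special type studied by Mestre. The bounds do not depend on the CM field, the field of definition or the degree of the isogeny.
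\end{abstract}

\maketitle

\section{Introduction}

A smooth projective complex curve $C$ of genus $g$ has \emph{maximal correspondences} if the Picard number of $C\times C$ equals $h^{1,1}$. This means that $JC$ is isogenous to $E^g$, where $E$ is an elliptic curve with complex multiplication \cite{B}. Such curves are a source of surfaces with maximal Picard number. They abound in genus $2$ and $3$; Beauville gives examples in genus $4$ and $10$, and points out how few are known. One would like to prove that they disappear in large genus. This is a case of the question of Ekedahl and Serre \cite{ES}: is the genus of a curve bounded when its Jacobian is isogenous to a product of elliptic curves?

That question is open over $\C$ (see \cite{A} for its present state). The answer is positive over a fixed finite field \cite{S2}, \cite{EHR}, and for curves with maximal correspondences defined over number fields of bounded degree \cite{CLZ}. The work on the Coleman--Oort conjecture, for instance \cite{LZ} and the recent preprint \cite{C}, leads to finiteness statements in each large genus, but does not exclude any genus. In this note we obtain absolute bounds for hyperelliptic curves.

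\begin{thm}\label{main}
Let $C$ be a hyperelliptic curve of genus $g$ over $\C$. Suppose that $JC$ is isogenous to $E^g$, where $E$ has complex multiplication by the imaginary quadratic field $K$.

$a)$ If $2$ is inert in $K$, then $g\leq 5$.

$b)$ If $2$ splits in $K$, then $g\leq 13$.

$c)$ If $2$ ramifies in $K$ and $g\geq 6$, the center of $\End(JC)$ is an order of odd conductor, and $C$ has an equation
\begin{equation}\label{mestre}
y^2=F(x^2)\,G(x)\ ,\qquad \deg F=g\ ,\quad \deg G\in\{1,2\}\ .
\end{equation}
\end{thm}

Thus $g\leq 13$ unless the center of $\End(JC)$ has discriminant $\equiv 8$ or $12 \pmod{16}$. In the first two cases the factors need not be isogenous to each other, and in the second they need not even be elliptic:

\begin{thm}\label{prod}
Let $C$ be a hyperelliptic curve of genus $g$ over $\C$.

$a)$ If $JC$ is isogenous to a product of elliptic curves with complex multiplication by fields in which $2$ is inert, then $g\leq 5$.

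$b)$ If $JC$ is of CM type and has ordinary reduction at some place of $\bar\Q$ above $2$, then $g\leq 13$. This applies in particular to products of elliptic curves with complex multiplication by fields in which $2$ splits.
\end{thm}

Part $b)$ is related to the results of Dwork--Ogus \cite{DO} and Oort--Sekiguchi \cite{OS}, who showed that the canonical lifting of an ordinary Jacobian need not be a Jacobian. In \S\ref{other} we give a similar statement without complex multiplication.

The theory of complex multiplication provides isogenies of small degree between $JC$ and some of its conjugates; this is the mechanism used by Edixhoven \cite{E} for the Andr\'e--Oort conjecture. At the prime $2$ it also describes their effect on the $2$-torsion. For a hyperelliptic curve the Galois group acts on the $2$-torsion by permuting the Weierstrass points, a constraint exploited by Zarhin \cite{Za}. We show that these two facts make a certain rank $2$ bundle on $\P^1\times\P^1$ unstable. As in Reider's method \cite{R}, Bogomolov's theorem then produces a correspondence of very small degree, which can be analyzed by hand.

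This does not settle the question of Ekedahl and Serre. The method says nothing about non-hyperelliptic curves, and it does not bound the genus in Theorem \ref{main}.$c)$. There the isogeny that we try to rule out does exist, in every genus: it was found by Mestre \cite{Me} for the curves \eqref{mestre}.

\section{Generalities}

Let $C$ and $C'$ be hyperelliptic curves of the same genus $g\geq 2$, with hyperelliptic involutions $\iota,\iota'$. We put $n:=2g+2$. We number their Weierstrass points $w_1,\dots,w_n$ and $w'_1,\dots,w'_n$, and denote by $x_i,x'_j$ the images of these points in $\P^1$.

\subsection{Points of order $2$}
The \emph{weight} of a vector of $\F_2^n$ is its number of nonzero coordinates. Let $W$ be the space of vectors of even weight, modulo $(1,\dots,1)$. The group $\mathfrak S_n$ acts faithfully on $W$. We identify $W$ with $JC[2]$ by $e_i+e_k\mapsto w_i-w_k$, and likewise with $JC'[2]$. A homomorphism between $JC$ and $JC'$ then induces an endomorphism of $W$.

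We say that an $n\times n$ matrix $M$ over $\F_2$ \emph{represents} $\varphi\in\End(W)$ if the weights of its rows $M_i$ all have the same parity, and $\varphi(e_i+e_k)$ is the class of $M_i+M_k$ for all $i,k$. The other matrices representing $\varphi$ are then
\begin{equation}\label{switch}
(M_{ij}+u_i+v_j)\ ,\qquad u,v\in\F_2^n\ .
\end{equation}

\subsection{Correspondences}
Let $S:=C\times C'$. A line bundle or a divisor $L$ on $S$ has a \emph{bidegree} $(a,b)$, where $a$ is its degree on $\{x\}\times C'$ and $b$ its degree on $C\times\{y\}$. We use the same convention on $\P^1\times\P^1$. By a \emph{fiber} we mean a fiber of either projection.

Let $[L]:JC\to JC'$ be the homomorphism defined by $L$. Every homomorphism is obtained in this way, and $[L]=0$ exactly when $L$ is a sum of pull-backs from the two factors (see \cite{BL}, 11.5). We write $\alpha^\dagger:JC'\to JC$ for the dual of $\alpha$, and put
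\[\langle\alpha,\beta\rangle:=\operatorname{Tr}\bigl(\beta^\dagger\alpha\,|\,H_1(C,\Q)\bigr)\ ,\qquad \|\alpha\|^2:=\langle\alpha,\alpha\rangle\ .\]
If $L_1,L_2$ have bidegrees $(a_1,b_1)$, $(a_2,b_2)$, the K\"unneth formula gives
\begin{equation}\label{int}
L_1\cdot L_2=a_1b_2+a_2b_1-\langle[L_1],[L_2]\rangle\ .
\end{equation}

Let $q:S\to\P^1\times\P^1$ be the natural map. Its Galois group is generated by $\kappa:=(\iota,1)$ and $\tau:=(\iota,\iota')$. We have $[\kappa^*L]=-[L]$ and $[\tau^*L]=[L]$. The fixed points of $\tau$ are the $n^2$ points $p_{ij}:=(w_i,w'_j)$, and $\tau$ acts as $-1$ on their tangent spaces. If $L$ is $\tau$-linearized, $\tau$ acts on $L$ at $p_{ij}$ by a sign $(-1)^{M_{ij}}$; we call $M$ the \emph{matrix of $L$}. For an invariant divisor $Z$, with the natural linearization of $\O_S(Z)$, the entry $M_{ij}$ is the multiplicity of $Z$ at $p_{ij}$ modulo $2$.

\begin{lem}\label{sign}
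$a)$ Let $L$ be a $\tau$-linearized line bundle of bidegree $(a,b)$, with matrix $M$. Then $M$ represents $[L]$ and ${}^tM$ represents $[L]^\dagger$. The rows of $M$ have weight $\equiv a$ and its columns have weight $\equiv b \pmod 2$.

$b)$ If $L$ is defined by an effective invariant divisor containing no fiber, these weights are at most $a$ and $b$ respectively.

$c)$ Every matrix representing a homomorphism $\alpha:JC\to JC'$ is the matrix of some $L$ with $[L]=\alpha$.
\end{lem}

\pr $a)$ The restriction of $L$ to $\{w_i\}\times C'$ is $\iota'$-linearized, so it has a nonzero invariant rational section. The divisor of this section is the sum of $\sum_j M_{ij}w'_j$ and of a pull-back from $\P^1$. This gives the assertions on the rows; for the columns, exchange $C$ and $C'$.

$b)$ The divisor passes through $p_{ij}$ whenever $M_{ij}=1$.

$c)$ There is a unique $L$ with $[L]=\alpha$ which is trivial on $\{w_1\}\times C'$ and $C\times\{w'_1\}$. It is isomorphic to $\tau^*L$, hence admits a linearization. Twisting by the divisors $\{w_i\}\times C'$ and $C\times\{w'_j\}$, we obtain all the matrices \eqref{switch}.\qed

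\medskip
Let us call a divisor on $S$ \emph{primitive} if it is effective and $\tau$-invariant, contains no fiber, and contains no divisor $q^*B$ with $B$ a curve in $\P^1\times\P^1$. Note that an irreducible curve in $S$ which is not a fiber, and has degree $1$ over one of the factors, is the graph of an isomorphism $C\to C'$, because the two curves have the same genus $\geq2$.

\begin{lem}\label{red}
Let $Z\neq0$ be a reduced primitive divisor, of bidegree $(a,b)$ and matrix $M$.

$a)$ We have $\|[Z]\|^2\leq 2ab+(2g-2)\min(a,b)$.

$b)$ The reduced curve $B:=q(Z)$ has bidegree $(a,b)$. The points where it meets $\{x_i\}\times\P^1$ with odd multiplicity are the points $(x_i,x'_j)$ with $M_{ij}=1$.

$c)$ If the rows of $M$ have weight $\leq2$, then $n(a-2)\leq 4b(a-1)$.
\end{lem}

\pr $a)$ Each component of $Z$ dominates $C$. By the adjunction and Hurwitz formulas,
\[Z^2+(a+b)(2g-2)=\deg\omega_Z\geq a(2g-2)\ .\]
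So $Z^2\geq -b(2g-2)$, and symmetrically $Z^2\geq -a(2g-2)$. Now apply \eqref{int}.

$b)$ The map $q$ is branched only along fibers. Since $Z$ is primitive, $Z$ and $\kappa Z$ have no common component, and $q^*B=Z+\kappa Z$. This gives the bidegree. As $\kappa$ acts trivially on $\{w_i\}\times C'$, the divisor cut by $B$ on $\{x_i\}\times\P^1$ pulls back to twice the divisor $Z_i$ cut by $Z$ on $\{w_i\}\times C'$. Its multiplicity is therefore even outside the points $x'_j$, and at $x'_j$ it equals that of $Z_i$ at $w'_j$. The latter is $\equiv M_{ij}\pmod 2$, because $Z$ has at $p_{ij}$ a local equation which is even or odd according to $M_{ij}$.

$c)$ The discriminant of the first projection $B\to\P^1$ is a nonzero form of degree $2b(a-1)$. By $b)$ there are at most $(a+2)/2$ points of $B$ above $x_i$, so the discriminant vanishes at each $x_i$ to order at least $(a-2)/2$.\qed

\section{Isogenies of small degree}

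In this section $\alpha:JC\to JC'$ is an isogeny satisfying the following condition, for some positive integer $m$:
\[\alpha^\dagger\alpha=m\ ,\quad\text{and $\alpha$ acts on $W$ as $1+\pi$ for some $\pi\in\mathfrak S_n$.}\leqno{(\mathrm H_m)}\]
We denote by $M$ the matrix with rows $e_i+e_{\pi(i)}$. It represents $\alpha$, and its rows and columns have weight $0$ or $2$. The point is that such a sparse matrix forces $\alpha$ to come from a divisor of small degree.

\begin{prop}\label{bog}
Assume $(\mathrm H_m)$ and $g^2-mg-1>0$. There is a primitive divisor $Z$ with $[Z]=\alpha$ and matrix $M$, whose bidegree $(a,b)$ consists of even integers with $2\leq a,b\leq g$ and
\begin{equation}\label{ineq}
(g+1-a)(g+1-b)\geq g^2-mg-1\ .
\end{equation}
\end{prop}

\pr Choose a linearized line bundle $L$ with $[L]=\alpha$ and matrix $M$ (Lemma \ref{sign}). Let $(a_0,b_0)$ be its bidegree, and $N\leq 4(g+1)$ the number of nonzero entries of $M$. The invariant part $\E$ of $q_*L$ is a rank $2$ vector bundle on $\P^1\times\P^1$.

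By \eqref{int} we have $L^2=2a_0b_0-2mg$, hence $\chi(L)=(a_0+1-g)(b_0+1-g)-mg$. By the holomorphic Lefschetz formula, the alternating sum of the traces of $\tau$ on $H^*(S,L)$ is $(n^2-2N)/4$. Twisting $L$ by $q^*\O(r,s)$ changes neither $[L]$ nor $M$, so
\[2\chi(\E(r,s))=(2r+a_0+1-g)(2s+b_0+1-g)-mg+(g+1)^2-\frac N2\ .\]
On the other hand, if $c_1(\E)$ has bidegree $(e,f)$, the Riemann--Roch formula reads
\[2\chi(\E(r,s))=(2r+e+2)(2s+f+2)+\frac12\bigl(c_1(\E)^2-4c_2(\E)\bigr)\ .\]
Comparing, we find that $-c_1(\E)$ has bidegree $(g+1-a_0,\,g+1-b_0)$, and
\[\frac12\bigl(c_1(\E)^2-4c_2(\E)\bigr)=(g+1)^2-mg-\frac N2\ \geq\ g^2-mg-1>0\ .\]

By Bogomolov's theorem (\cite{Bo}, see also \cite{R}), $\E$ contains an invertible subsheaf $A$ such that $2A-c_1(\E)$ has positive degree on ample divisors and has square $\geq c_1(\E)^2-4c_2(\E)$. Replacing $L$ by $L\otimes q^*A^{-1}$, we may assume that $A$ is trivial. Then $a_0,b_0\leq g$, the pair $(a_0,b_0)$ satisfies \eqref{ineq}, and $L$ has a nonzero invariant section. The divisor $Z_0$ of this section has matrix $M$.

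Remove from $Z_0$ all the fibers, and then divisors of the form $q^*B$ as long as possible. We get a primitive divisor $Z$ with $[Z]=\alpha$, whose bidegree $(a,b)$ still satisfies \eqref{ineq}. The divisors $q^*B$ have even multiplicity at each $p_{ij}$. Hence $Z$ has matrix $(M_{ij}+u_i+v_j)$, where $u_i$ and $v_j$ are the multiplicities of $\{w_i\}\times C'$ and $C\times\{w'_j\}$ in $Z_0$, modulo $2$. The vector $v$ has weight $\leq a_0-a$. If some $u_i$ were nonzero, the $i$-th row would have weight at least
\[n-2-(a_0-a)\geq g+a\ ,\]
contradicting Lemma \ref{sign}.$b)$. So $u=0$, and similarly $v=0$. Thus $Z$ has matrix $M$, and $a,b$ are even by Lemma \ref{sign}.$a)$. They are positive because $Z$ is nonzero and contains no fiber.\qed

\medskip
We will need three values of $m$.

\begin{prop}\label{small}
$a)$ Assume $(\mathrm H_4)$ and $g\geq6$. Then $\alpha$ is divisible by $2$.

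$b)$ Assume $(\mathrm H_8)$ and $g\geq14$. Then $\alpha=2[Y]$, where $Y$ is a primitive divisor whose two degrees have sum $\leq5$.

$c)$ Assume $(\mathrm H_2)$, $\pi^2=1$ and $g\geq3$. Then $C$ has an equation of the form \eqref{mestre}.
\end{prop}

\pr In each case Proposition \ref{bog} applies; let $Z$ and $(a,b)$ be as stated there.

\smallskip
$a)$ For $g\geq6$ we have $(g-3)^2<g^2-4g-1$, so one of the integers $a,b$ equals $2$; the other one is $\leq g$. If $Z$ were reduced, Lemma \ref{red}.$a)$ would give
\[8g=\|\alpha\|^2\leq 4g+2(2g-2)\ ,\]
which is false. Since $Z$ has degree $2$ over one factor and contains no fiber, it is twice an irreducible curve.

\smallskip
$b)$ For $g\geq14$ we have $(g-5)^2<g^2-8g-1$, so \eqref{ineq} implies $a+b\leq10$. Write $Z=Z_1+2Y$ with $Z_1$ reduced and $Y$ effective. Both divisors are primitive, and $Z_1$ has matrix $M$. It suffices to prove that $Z_1=0$; suppose the contrary.

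The bidegree $(a_1,b_1)$ of $Z_1$ consists of positive even integers. Exchanging $C$ and $C'$ if necessary we may assume $a_1\geq b_1$, so that $b_1\leq4$. If $a_1\geq4$, Lemma \ref{red}.$c)$ gives $n\leq16(a_1-1)/(a_1-2)\leq24$, whereas $n\geq30$. Therefore $a_1=b_1=2$, and $\beta:=[Z_1]$ satisfies $\|\beta\|^2\leq4g+4$ by Lemma \ref{red}.$a)$.

Since $\|\alpha\|^2=16g$, the divisor $Y$ is nonzero. The sum of its two degrees is $\leq3$, so $Y$ is the graph of an isomorphism, and $\gamma:=[Y]$ satisfies $\|\gamma\|^2=2g$. There are two possibilities.

$\bullet$ $Y$ is not contained in $Z_1$. Then $Z_1\cdot Y\geq0$, that is $\langle\beta,\gamma\rangle\leq4$, and
\[16g=\|\beta+2\gamma\|^2\leq(4g+4)+16+8g\ .\]

$\bullet$ $Z_1=Y+Y'$, where $Y'$ is the graph of an isomorphism; put $\gamma':=[Y']$. As $Z_1$ is primitive we have $\kappa Y'\neq Y$. Hence $Y\cdot\kappa Y'\geq0$, that is $\langle\gamma,\gamma'\rangle\geq-2$, and
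\[16g=\|3\gamma+\gamma'\|^2\geq20g-12\ .\]
Both inequalities are false for $g\geq14$.

\smallskip
$c)$ For $g\geq3$ we have $(g-2)^2<g^2-2g-1$, so $a=b=2$. The kernel of $\alpha$ is a subgroup of order $2^g$ of $JC[2]$. Thus $1+\pi$ has rank $g$ on $W$, and $\pi$ is a product of at least $g$ disjoint transpositions. In particular $M\neq0$, so $Z$ is reduced.

Let $B=q(Z)$. Associating to $x\in\P^1$ the divisor cut by $B$ on $\{x\}\times\P^1$ defines a morphism $h:\P^1\to|\O_{\P^1}(2)|$, given by quadratic forms without common zero. If $\pi(i)\neq i$, Lemma \ref{red}.$b)$ shows that
\[h(x_i)=x'_i+x'_{\pi(i)}=h(x_{\pi(i)})\ .\]
So $h$ is not an isomorphism onto a conic; it is a double covering of a line, whose involution exchanges $x_i$ and $x_{\pi(i)}$. Choose the coordinate so that this involution is $x\mapsto-x$. Then $2g$ of the branch points of $C$ are the roots of a polynomial $F(x^2)$, and the last two, one of which may be $\infty$, give $G$.\qed

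\section{Lattices in the Tate module}

We now fix $C$ and the numbering of its Weierstrass points. Let $T$ be the $2$-adic Tate module of $JC$ and $V:=T\otimes\Q$, so that $T/2T=W$. We say that $s\in\GL(V)$ is \emph{admissible} if there exist

$\bullet$ a hyperelliptic curve $C'$ of genus $g$, with numbered Weierstrass points;

$\bullet$ an isomorphism $\theta:T\to T_2(JC')$ inducing the identity on $W$;

$\bullet$ an element $\alpha\in\Hom(JC,JC')\otimes\Z[\frac12]$ which acts on $V$ as $\theta\circ s$, and such that $\alpha^\dagger\alpha=m$ for some $m\in2^{\Z}$.

\noindent In the applications $C'$ will be a conjugate of $C$.

Computing the degree of $\alpha$ shows that $m^{-g}\det s$ is a unit. The element $\alpha$ is a homomorphism if and only if $s\in\End(T)$, and it then acts on $W$ as $s$ does. The product of an admissible element by a scalar in $\Q_2^*$ is admissible: a power of $2$ can be absorbed in $\alpha$, and a unit in $\theta$.

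\begin{lem}\label{adm}
Assume $g\geq6$.

$a)$ An admissible element of $\GL(T)$ acts on $W$ as an element of $\mathfrak S_n$.

$b)$ No admissible element $\omega\in\End(T)$ satisfies $\omega^2+\omega+1=0$.

$c)$ Let $u$ be admissible, with $\det u\in\Z_2^*$ and $2u\in\End(T)$. If $2u+1$ or $2u-1$ is an admissible element of $\GL(T)$, then $u\in\End(T)$.
\end{lem}

\pr $a)$ Here $m=1$, so $\alpha$ is an isomorphism of principally polarized abelian varieties. By the Torelli theorem it comes, up to sign, from an isomorphism $C\to C'$. This isomorphism maps Weierstrass points to Weierstrass points.

$b)$ By $a)$, $\omega$ would act on $W$ as a permutation of order $3$ without nonzero fixed vector. Since $n\geq14$, this permutation has more than two orbits in $\{1,\dots,n\}$, all of odd size. The union of two of them defines a nonzero fixed vector, a contradiction.

$c)$ By $a)$ the isogeny associated to $s=2u$ satisfies $(\mathrm H_4)$. It is divisible by $2$ by Proposition \ref{small}.$a)$.\qed

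\begin{prop}\label{quad}
Let $\Lambda\subset\End(V)$ be a quadratic \'etale $\Q_2$-algebra over which $V$ is free, with maximal order $\O_\Lambda$. Suppose that every element of $\Lambda^*$ is admissible.

$a)$ If $\Lambda$ is an unramified field, then $g\leq5$.

$b)$ If $\Lambda=\Q_2\times\Q_2$, then $g\leq13$.

$c)$ If $\Lambda$ is a ramified field and $g\geq6$, then $\O_\Lambda\subset\End(T)$ and $C$ has an equation of the form \eqref{mestre}.
\end{prop}

\pr We may assume $g\geq6$. For $s\in\Lambda$ we have $\det s=\mathrm N_{\Lambda/\Q_2}(s)^g$. Write $\O_\Lambda=\Z_2[\xi]$, where $\xi$ is a primitive cube root of unity in case $a)$, the idempotent $(1,0)$ in case $b)$, and a uniformizer in case $c)$. The order $\O:=\Lambda\cap\End(T)$ equals $\Z_2+2^k\xi\,\Z_2$ for some $k\geq0$. It is stable under conjugation, so $\O^*=\O\cap\O_\Lambda^*$.

Suppose $k\geq1$, and $k\geq2$ in case $b)$. Then $u:=1+2^{k-1}\xi$ is a unit of $\O_\Lambda$, with
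\[u\notin\O\ ,\qquad 2u\in\O\ ,\qquad 2u+1\in\O^*\ .\]
This contradicts Lemma \ref{adm}.$c)$. Therefore $k=0$ in cases $a)$ and $c)$, and $k\leq1$ in case $b)$.

\smallskip
In case $a)$ we get $\xi\in\End(T)$, contradicting Lemma \ref{adm}.$b)$.

\smallskip
In case $c)$ the unit $1+\xi$ acts on $W$ as a permutation $\pi$, and $\pi^2=1$ because $\xi^2\in2\O$. The isogeny associated to $\xi$ satisfies $(\mathrm H_2)$, so Proposition \ref{small}.$c)$ applies.

\smallskip
In case $b)$ suppose $g\geq14$. The element $s=(4,2)$ belongs to $\O$, and $1+s$ to $\O^*$, so the isogeny $\alpha$ associated to $s$ satisfies $(\mathrm H_8)$. By Proposition \ref{small}.$b)$ we have $\alpha=2\beta$, with $\beta=[Y]$ and $Y$ primitive of bidegree $(a,b)$, $a+b\leq5$. On the Tate modules,
\[\beta=\theta\circ(2,1)\qquad\text{and}\qquad\beta^\dagger=2\beta^{-1}=(1,2)\circ\theta^{-1}\ .\]
The sum of the endomorphisms of $W$ induced by $\beta$ and $\beta^\dagger$ is therefore the identity. Let $P$ be the matrix of $Y$. By Lemma \ref{sign}.$a)$ and \eqref{switch},
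\[P+{}^tP+I=(u_i+v_j)\qquad\text{for some }u,v\in\F_2^n\ .\]
By Lemma \ref{sign}.$b)$ the rows and columns of this matrix have weight $\leq6$. Any two rows are equal or complementary, and $n>12$, so they are all equal. The columns are then constant, hence zero. This is absurd, since the diagonal entries of $P+{}^tP+I$ are equal to $1$.\qed

\section{Jacobians with complex multiplication}

Suppose that $JC$ is of CM type. Let $(K_i,\Phi_i)$ be the CM types of its distinct simple isogeny factors. The center of $\End(JC)\otimes\Q$ is $\mathcal K:=\prod K_i$, and the Rosati involution acts on it by complex conjugation. Let $R\subset\C$ be the compositum of the reflex fields. The \emph{reflex norm} is a homomorphism of tori, which gives a map
\[\nu:(R\otimes\Q_2)^*\longrightarrow(\mathcal K\otimes\Q_2)^*\subset\GL(V)\ ,\qquad\text{with}\quad\nu(t)\,\overline{\nu(t)}=\mathrm N_{R/\Q}(t)\ .\]
Explicitly, let $\mathfrak t$ be the $(\mathcal K\otimes R)$-module such that $\mathcal K$ acts on $\mathfrak t\otimes_R\C$ by the characters in $\bigcup\Phi_i$, each with multiplicity one. Then $\nu(t)$ is the determinant over $\mathcal K\otimes\Q_2$ of $t$ acting on $\mathfrak t\otimes\Q_2$.

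We use the main theorem of complex multiplication in the following form (\cite{Mi}, Theorem 11.2, applied to each simple factor). \emph{For each $t\in(R\otimes\Q_2)^*$ there exist an automorphism $\sigma$ of $\C$ and a quasi-isogeny $\alpha:JC\to(JC)^\sigma$ which acts as $\sigma\circ\nu(t)$ on $V$, and as $\sigma$ on the $\ell$-adic Tate module for every odd prime $\ell$.}

\begin{prop}\label{cm}
The elements $\nu(t)$ are admissible.
\end{prop}

\pr Take $C'=C^\sigma$ and $w'_i=\sigma(w_i)$, and let $\theta$ be induced by $\sigma$. Since $\alpha$ is integral at the odd primes, it lies in $\Hom(JC,JC')\otimes\Z[\frac12]$. Now $\sigma$ multiplies the Weil pairings by a unit, the cyclotomic character, and $\nu(t)$ multiplies the $2$-adic one by the scalar $\mathrm N_{R/\Q}(t)$. Hence $\alpha^\dagger\alpha$ acts as a scalar on each rational Tate module. It is therefore a rational number. This number is positive and is a unit at each odd prime, so it belongs to $2^{\Z}$.\qed

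\medskip
\noindent\textit{Proof of Theorem \ref{main}} : Here $\mathcal K=R=K$ and $\nu$ is the identity, so Proposition \ref{quad} applies with $\Lambda=K\otimes\Q_2$. The order $\Lambda\cap\End(T)$ is the $2$-adic completion of the center of $\End(JC)$, which gives the assertion on the conductor.\qed

\medskip
\noindent\textit{Proof of Theorem \ref{prod}} : $a)$ The field $R$ is the compositum of the quadratic fields $K_i$. Let $v$ be a place of $R$ above $2$. Since $2$ is inert in each $K_i$, the completion $R_v$ is the unramified quadratic extension of $\Q_2$, and is identified with each $K_i\otimes\Q_2$. The restriction of $\nu$ to $R_v^*$ is then the diagonal embedding, and we apply Proposition \ref{quad}.$a)$ with $\Lambda=R_v$.

$b)$ Use the given place to embed $\bar\Q$ in $\bar\Q_2$. By the Shimura--Taniyama formula, the slopes of the reduction are the numbers $\#(\Phi_i\cap H)/\#H$, where $H$ runs over the orbits of $\mathrm{Gal}(\bar\Q_2/\Q_2)$ in $\Hom(K_i,\bar\Q_2)$. The reduction being ordinary, each $\Phi_i$ is a union of orbits. Hence $R_v=\Q_2$ for the induced place $v$, and $\mathfrak t\otimes_RR_v$ is the ideal of $\mathcal K\otimes\Q_2$ generated by an idempotent $e$ with $e+\bar e=1$. For $t\in R_v^*$ we get $\nu(t)=te+\bar e$. The subspaces $eV$ and $\bar eV$ are dual under the Weil pairing, so $V$ is free over $\Lambda:=\Q_2e\oplus\Q_2\bar e$. Every element of $\Lambda^*$ is a scalar multiple of some $\nu(t)$, and we apply Proposition \ref{quad}.$b)$.\qed

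\medskip
Let us come back to surfaces. Theorem \ref{main} applies to a hyperelliptic curve $C$ whenever $\mathrm{Sym}^2C$, or the product of $C$ with a curve of positive genus, has maximal Picard number (\cite{B}, \S4). It also applies to a class of isotrivial elliptic surfaces:

\begin{cor}
Let $E:y^2=x^3+Ax+B$ have complex multiplication by a field of odd discriminant $d$, and let $f\in\C[t]$ be a squarefree polynomial. If the elliptic surface $X$ defined by $f(t)\,y^2=x^3+Ax+B$ has maximal Picard number, then $p_g(X)\leq13$, and $p_g(X)\leq5$ if $d\equiv5\pmod8$.
\end{cor}

\pr Let $C$ be the curve $z^2=f(t)$; we may assume that its genus $g$ is at least $2$. The surface $X$ is birational to $(C\times E)/(\iota,-1)$, and the quotient map induces an isomorphism on holomorphic $2$-forms. Thus $p_g(X)=g$, and $C\times E$ has maximal Picard number (\cite{B}, \S2). By \cite{B}, \S4, $JC$ is then isogenous to $E^g$.\qed

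\section{Other isogeny classes}\label{other}

Admissible elements also arise from large Galois images. The existence of abelian varieties over $\bar\Q$ which are not isogenous to any Jacobian is known by \cite{CO}, \cite{T} and \cite{MZ}. For hyperelliptic Jacobians our method gives a direct criterion, which covers all products and powers at once.

\begin{thm}\label{gal}
Let $A_1,\dots,A_r$ be principally polarized abelian varieties over a subfield $k$ of $\C$. Suppose that the image of $\mathrm{Gal}(\bar k/k)$ in $\prod_i\prod_\ell\GL(T_\ell A_i)$ contains the group $\Gamma:=\prod_i\mathrm{Sp}(T_2A_i)$, embedded with trivial components at the odd primes. Then no product $A=\prod A_i^{n_i}$ of dimension $\geq6$ is isogenous over $\C$ to a hyperelliptic Jacobian.
\end{thm}

\pr Suppose that $\varphi:A_\C\to JC$ is an isogeny, and use it to let $\Gamma$ act on $V$. An endomorphism of $A_\C$ is defined over a finite extension of $k$, so it commutes with a subgroup of finite index of $\Gamma$, hence with $\Gamma$ by Zariski density. Therefore $\Gamma$ preserves the Weil pairing of every polarization of $A_\C$, in particular of the one coming from $JC$.

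Given $s\in\Gamma$, choose an automorphism $\sigma$ of $\C$ over $k$ which acts on the Tate modules as $s^{-1}$. The quasi-isogeny $\alpha:=\varphi^\sigma\circ\varphi^{-1}$ acts as $\sigma\circ s$ on $V$, and as $\sigma$ at the odd primes. As in Proposition \ref{cm}, it follows that $s$ is admissible.

Symplectic bases give a subgroup $\Gamma_0\subset\Gamma$ which is a product of copies of $\SL_2(\Z_2)$, one for each hyperbolic plane. It is generated by subgroups $\{1+tU\ |\ t\in\Z_2\}$ with $U^2=0$. Suppose that such a $U$ does not preserve $T$, and let $j\geq1$ be minimal with $2^jU\in\End(T)$. Then $u:=1+2^{j-1}U$ contradicts Lemma \ref{adm}.$c)$, because $2u-1=1+2^jU$ is an admissible element of $\GL(T)$. Hence $\Gamma_0$ preserves $T$. But $\Gamma_0$ contains an element $\omega$ with $\omega^2+\omega+1=0$, contradicting Lemma \ref{adm}.$b)$.\qed

\begin{ex}
Let $k\neq\Q$ be a number field. By \cite{Zy}, for almost all elliptic curves $E$ over $k$, in the sense of density, the Galois image contains $\SL_2(\hat\Z)$. For these curves, no power $E^g$ with $g\geq6$ is isogenous over $\C$ to a hyperelliptic Jacobian.
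\end{ex}

\begin{ex}
The same conclusion holds for the curve $E:y^2+y=x^3-x$ over $\Q$. Its Galois image consists of the elements $s\in\GL_2(\hat\Z)$ whose signature on $E[2]\smallsetminus\{0\}$ equals the Legendre symbol of $\det s$ modulo $37$ (\cite{S1}, 5.5). Let $\Lambda$ be the unramified quadratic extension of $\Q_2$. The image contains the subgroup $\O_\Lambda^*\subset\GL_2(\Z_2)$, since this subgroup acts on $E[2]$ through a group of order $3$. Its elements are similitudes for every polarization of $E^g$, so the argument above shows that they are admissible. Proposition \ref{quad}.$a)$ then gives $g\leq5$.
\end{ex}

\end{document}
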